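# Electric correlators of non-integrable dimers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For square-lattice dimers with a weak plaquette interaction, we prove sharp Coulomb-gas asymptotics for the correlators $\langle\prod_j e^{i\alpha_jh_{x_j}}\rangle$ of the height function, without coarse-graining. The charges may be complex and may lie in any given compact subset of the strip $|\operatorname{Re}\alpha|<\pi$. We also determine the two-point function at and near the boundary value $\alpha=\pi$. This settles a question of Giuliani, Mastropietro and Toninelli. It also strengthens their cumulant bounds to convergence, with factorial constants and a power-law rate.

## 1. Results

Weight a perfect matching of the square lattice by $e^{\lambda}$ for each face carrying two parallel dimers. Let $\langle\cdot\rangle$ be the infinite-volume measure constructed in [GMT17] for small real $\lambda$. Identify faces with their centres. The height function is defined by
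$$h_x-h_y=\sum_b\sigma_b(\mathbf 1_b-\tfrac14).$$
The sum is over the bonds crossed by a dual path from $x$ to $y$, and $\sigma_b=\pm1$ according as the white endpoint of $b$ is on the right or the left. We regard $h$ as constant on faces and write $h(\varphi)=\int h\varphi$ when $\int\varphi=0$.

### Previous work

The main theorem of [GMT17] states that
$$\langle(h_x-h_y)^2\rangle=\frac K{\pi^2}\log|x-y|+O(1),\tag{1}$$
where $K=K(\lambda)$ is analytic and $K(0)=1$. It also states that the $n$-th cumulant of $h_x-h_y$ is bounded by a constant $C_n$ for $n\ge3$. The constants obtained there grow like $(n!)^\beta$ with $\beta>1$, which is too fast to sum. The asymptotics of the *electric correlator* $\langle e^{i\alpha(h_x-h_y)}\rangle$ is left open, even for small $\alpha$ [GMT17, Remark 2].

It was later shown that the anomalous dimer–dimer exponent equals $2K$ [GMT17b]. The analysis was extended to tilted states [GMT20], weakly non-planar graphs [GRT] and the vicinity of the frozen phase [GMRT]. The introduction of [GMT20] identifies the electric correlator at $\alpha=\pi$ as the missing ingredient in Kadanoff's relation $X_p=X_e/4$ [Ka]. It notes that the method gives this correlator only after coarse-graining.

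For $\lambda=0$, electric correlators were computed by Pinson [P] and Dubédat [D]. For the integrable six-vertex model there are recent non-perturbative free-field limits [DKLM, ADHLM]. I know of no earlier proof of the electric asymptotics for a non-integrable dimer model.

### New results

Put $\Delta(\alpha)=K\alpha^2/2\pi^2$.

**Theorem 1.** Let $\mathcal A$ be a closed rectangle centred at $0$ in the strip $|\operatorname{Re}\alpha|<\pi$. There is $\lambda_0>0$ such that, for $|\lambda|<\lambda_0$, there is an even, holomorphic, zero-free function $C_\lambda$ on $\mathcal A$ with the following property. For all $N\ge2$ and $L\ge1$ there is $\theta>0$ such that
$$\Big\langle\prod_{j=1}^Ne^{i\alpha_jh_{x_j}}\Big\rangle=\prod_jC_\lambda(\alpha_j)\prod_{i<j}|x_i-x_j|^{K\alpha_i\alpha_j/2\pi^2}\,\big(1+O(R^{-\theta})\big),$$
uniformly over $\alpha_j\in\mathcal A$ with $\sum_j\alpha_j=0$ and faces with $R\le|x_i-x_j|\le LR$ for $i\ne j$.

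As $\lambda\to0$, $C_\lambda$ converges uniformly to $C_0(\alpha)=2^{-s^2/2}G(1+s)G(1-s)$, where $s=\alpha/2\pi$ and $G$ is the Barnes function.

The quantity $\varepsilon_{xy}=e^{2\pi i(h_x-h_y)}$ is a deterministic fourth root of unity. The correlator is therefore $2\pi$-periodic up to a phase, so the strip cannot be enlarged. At its edge two terms compete.

**Theorem 2.** There are $\delta,\theta,\lambda_0>0$ such that, for $|\lambda|<\lambda_0$, the function $C_\lambda^2$ extends holomorphically and without zeros to $|\alpha-\pi|\le\delta$. Uniformly on this disc, with $R=|x-y|$,
$$\langle e^{i\alpha(h_x-h_y)}\rangle=\frac{C_\lambda^2(\alpha)}{R^{\Delta(\alpha)}}\big(1+O(R^{-\theta})\big)+\varepsilon_{xy}\frac{C_\lambda^2(2\pi-\alpha)}{R^{\Delta(2\pi-\alpha)}}\big(1+O(R^{-\theta})\big).$$
In particular,
$$\langle e^{i\pi(h_x-h_y)}\rangle=(1+\varepsilon_{xy})\,C_\lambda^2(\pi)\,R^{-K/2}+O(R^{-K/2-\theta}).$$

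Together the theorems cover the two-point function for all real $\alpha$ with one $\lambda_0$. By [GMT17b], the exponent $K/2$ is one quarter of the dimer–dimer exponent. This is the form Kadanoff's relation takes in this model. We do not treat the Ashkin–Teller model itself, nor tilted states.

**Corollary 3.** Fix $\varrho<\pi$. Let $\lambda$ be small and $R=|x-y|$ large.

(a) For all $n\ge2$, the $n$-th cumulant of $h_x-h_y$ equals
$$\mathbf 1_{n=2}\,\frac K{\pi^2}\log R+c_n+O(n!\,\varrho^{-n}R^{-\theta}).$$
Here $|c_n|\le Cn!\,\varrho^{-n}$, $c_n=0$ for odd $n$, and the constants do not depend on $n$.

(b) Let $V$ be the variance of $h_x-h_y$. Uniformly over $t$ with $e^{2\pi it}=\varepsilon_{xy}$,
$$\mathbb P(h_x-h_y=t)=(2\pi V)^{-1/2}e^{-t^2/2V}+O(V^{-5/2}).$$

### Method

Instead of summing along a path, we couple the dimers to the Coulomb field of the charges. At each scale, the smooth part of this field is a small perturbation. The rest is large but localized, and we keep it as a multiplicative defect in a Banach algebra.

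The defect evolves linearly, under operators converging to a limit $T(\alpha)$. At $\lambda=0$ we prove that $T(\alpha)$ has a spectral gap throughout the strip. The gap persists for small $\lambda$. The leading eigenvalue is then identified from the smooth free-field limit by the maximum principle.

The Banach-space treatment of fermionic renormalization follows ideas of [GK, Le, GMR]. Viewing a charge as a singular potential in a Cauchy–Riemann operator is an idea from [D]. The flow of the marginal couplings is imported from [GMT17]; Section 3 states exactly what is used.

Constants $C,c,\theta>0$ may change from line to line and are uniform in small $\lambda$. The parameters are chosen in the order $\kappa_0,\rho,r,M,\kappa,\lambda_0$. In expressions such as $C/\rho$, the constant $C$ does not depend on $\rho$ or $r$.

## 2. Grassmann functionals

### Spaces

The fields on $\mathbb R^2$ are Grassmann fields $\psi^\pm_\omega$, $\omega=\pm$, and a commuting vector field $a$. A *test function* is a function whose Fourier transform lies in $C_c^\infty(\{|p|<3\})$.

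A functional is a sum $F=\sum F_{n,m}$, with $n$ even, of terms
$$\int F_{n,m}(d\mathbf x)\,\psi(x_1)\cdots\psi(x_n)\,a(x_{n+1})\cdots a(x_{n+m}).$$
The kernels are complex measures, and component indices are included in $\mathbf x$. We identify kernels that define the same form on test functions, after antisymmetrizing in $\psi$ and symmetrizing in $a$. By approximation, such kernels also agree when all arguments but one are merely bounded with compact spectrum in $\{|p|<3\}$. The operations below therefore respect the identification.

All norms are infima over representatives. The *box norm* is
$$\|F\|=\sum_{n,m}\rho^nr^m\sup_{i,Q}\int_{x_i\in Q}e^{\kappa_0\sqrt{\operatorname{diam}\mathbf x}}\,|F_{n,m}|(d\mathbf x),$$
where $Q$ runs over all translates of $[0,1)^2$. We use three spaces.

- $\mathfrak B$ consists of functionals with $2\mathbb Z^2$-periodic kernels and no $(0,0)$ or $(0,1)$ term, with the box norm.
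- $\mathfrak V$ consists of functionals of $\psi$ alone, modulo constants and not necessarily periodic, with the box norm.
- For $0\le\kappa\le\kappa_0/2$, $\mathfrak D_\kappa$ consists of functionals of $\psi$ alone, including a constant term $X(0)$, with norm
$$\|X\|_\kappa=\sum_n\rho^n\int e^{\kappa\sqrt{\max_i|x_i|}}\,|X_n|(d\mathbf x).$$

The space $\mathfrak D_\kappa$ is a commutative Banach algebra, and we call its elements *defects*. The translate $\tau_\xi X$ of a defect is *anchored at $\xi$*.

Fix $\tilde\eta$ whose Fourier transform is compactly supported, of Gevrey class 2, and equal to $1$ on $|p|\le6$. Then $\tilde\eta$ and its derivatives decay like $e^{-c\sqrt{|x|}}$. Since $\partial\psi=(\partial\tilde\eta)*\psi$ on test functions, a derivative can be absorbed into a kernel at the cost of a constant, provided $\kappa_0$ is small.

Define dilations by $\mathsf d\psi=2^{-1/2}\psi(\cdot/2)$ and $\mathsf da=2^{-1}a(\cdot/2)$, and put
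$$\mathcal S_zF(\psi,a)=F\big((1+z)^{-1/2}\mathsf d\psi,\mathsf da\big),\qquad\mathcal S=\mathcal S_0.$$
The map $\mathcal S$ multiplies the box norm of $F_{n,m}$ by at most $2^{2-n/2-m}$. It multiplies the defect norm of $X_n$ by at most $2^{-n/2}$. Hence, for $|z|\le1/20$, $\mathcal S_z$ is bounded from radius $3\rho/4$ to radius $\rho$, and is holomorphic in $z$.

### Gaussian integration

Let $\zeta$ be a Gaussian Grassmann field whose only nonzero covariances are $E\,\zeta^-_\omega(x)\zeta^+_\omega(y)=\Gamma_\omega(x-y)$. Assume that $\Gamma$ is a test function with $|\Gamma(x)|\le Ce^{-3\kappa_0\sqrt{|x|}}$. Write $E^T(F_1;\dots;F_s)$ for the joint cumulant in $\zeta$ of the $F_i(\psi+\zeta,a)$.

A covariance has *Gram constant* $\mathsf g$ if it equals $(u_x,v_y)$ for Hilbert-space vectors of norm at most $\mathsf g$. For $\Gamma$ one can take $\mathsf g^2=\|\hat\Gamma\|_1$.

**Lemma 4.** For large $\rho$,
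$$\|E^T(F_1;\dots;F_s)\|_{\text{radius }3\rho/4}\le s!\,(C/\rho^2)^{s-1}\prod_i\|F_i\|.$$
This holds in the box norm. It also holds when the left side and $F_1$ are measured in $\mathfrak D_\kappa$. If several $F_i$ are defects, it holds with the left side in $\mathfrak D_0$. In that case there is an extra factor $e^{-\kappa\sqrt d}$ when two of their anchors are at distance $d$.

*Proof.* We use the Battle–Brydges–Federbush formula [GMT17, Lemma 3]. It writes a cumulant of monomials as a sum over spanning trees of contractions, each multiplied by an averaged determinant of the remaining $\zeta$'s. By the Gram–Hadamard inequality, that determinant costs at most $\mathsf g$ per field.

Take $\rho\ge8\mathsf g$. A vertex with $n$ fields and $d_i$ tree lines contributes at most
$$\frac{n!}{(n-d_i)!}\,(3\rho/4+\mathsf g)^{n-d_i}\le d_i!\,(8/\rho)^{d_i}\rho^n.$$
We have $\sum d_i=2(s-1)$, and Cayley's formula gives $\sum_{\rm trees}\prod d_i!\le8^{s-1}s!$.

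Root the tree at the defect, or at the vertex whose argument is confined to $Q$. Integrate from the leaves, splitting the ends of each line into unit squares. Each line then costs a constant. Since the square root is subadditive, the weight of the whole cluster is at most the product of the weights of its vertices and lines. The same product dominates $e^{\kappa\sqrt d}$ when the cluster joins two anchors at distance $d$. ∎

For $V$ of box norm at most $2$, we can therefore define
$$\mathcal RV=\sum_{s\ge1}\frac1{s!}E^T(V;\dots;V),\qquad E_V[X_1;\dots;X_N]=\sum_{s\ge0}\frac1{s!}E^T(X_1;\dots;X_N;\underbrace{V;\dots;V}_s).$$
Formally, $\mathcal RV=\log Ee^V$ and $E_V[X]=E[Xe^V]/E[e^V]$. These maps are holomorphic in $V$ and $\Gamma$, and hence locally Lipschitz. The moment–cumulant formula holds for $E_V$, because it holds at each order in $V$.

Suppose that $U\in\mathfrak D_0$ and that $V,V+U$ lie in the unit ball of $\mathfrak V$. Then
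$$E_V[Xe^U]=E_{V+U}[X]\;e^{\mathcal R(V+U)-\mathcal RV},\tag{2}$$
where the exponent means $\int_0^1E_{V+tU}[U]\,dt\in\mathfrak D_0$. Indeed, $\partial_tE_{V+tU}[Y]=E_{V+tU}[Y;U]$. It follows that $E_{V+tU}[Xe^{(1-t)U}]\exp\int_0^tE_{V+t'U}[U]\,dt'$ is constant in $t$.

### Localization

Call a functional *local* if it is a linear combination of integrals over $\mathbb R^2$ of monomials $\psi\psi$, $\psi\partial\psi$, $\psi^4$, $a\psi\psi$, $aa$.

**Lemma 5.** There is a projection $\mathcal L$ of $\mathfrak B$ onto the local functionals such that $\|\mathcal L\|\le C$ and $\|\mathcal S^k(1-\mathcal L)\|\le C2^{-k}$. The constant does not depend on $\rho$ or $r$.

*Proof.* If $n/2+m\ge3$, put $\mathcal LF_{n,m}=0$; the bound is power counting.

In the other cases, Taylor expand all fields about the corner $x_0\in2\mathbb Z^2$ of the period cell containing $x_1$. Expand to first order for $(n,m)=(2,0)$ and to order zero otherwise. The main term is a sum over $x_0$ of monomials at $x_0$. Define $\mathcal LF$ by replacing this sum with $\frac14\int dx_0$.

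After three or more dilations, the product of the fields has spectrum in $|p|<\pi$. The sum then equals the integral, by Poisson summation.

The Taylor remainder carries two derivatives in the case $(2,0)$ and one in the other cases. Each derivative gains $2^{-k}$ under $\mathcal S^k$. The accompanying factor $C(1+\operatorname{diam}\mathbf x)^2$ is absorbed by the weight, because dilation shrinks diameters.

No nonzero local functional has $\mathcal S^kF\to0$ on test functions. So $\mathcal L$ does not depend on the representative and is a projection, and $\ker\mathcal L$ is $\mathcal S$-invariant. ∎

### Linear recursions

An operator $T$ has *dominant eigenvalue* $\nu\neq0$ if $\nu^{-n}T^n$ converges exponentially, in norm, to a rank-one projection. Equivalently, $\nu$ is algebraically simple and the rest of the spectrum lies in a smaller disc. By standard perturbation theory, this property is stable under small perturbations, uniformly on compact families. The eigenvalue and the projection depend holomorphically on $T$.

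**Lemma 6.** Suppose $\sup_n\|T^n\|<\infty$.

(a) If $\sum_k\|T_k-T\|\le C$, the products $T_k\cdots T_j$ are uniformly bounded.

(b) Suppose $T^n=\sum_i\nu_i^n\Pi_i+O(2^{-\theta n})$, with finitely many projections $\Pi_i$ and $2^{-\theta/2}\le|\nu_i|\le1$. If $v_{k+1}=Tv_k+O(2^{-\theta k})$, then
$$v_k=\sum_i\nu_i^kc_i+O(2^{-\theta k/2}),\qquad c_i=\Pi_i\Big(v_0+\sum_{j\ge0}\nu_i^{-j-1}(v_{j+1}-Tv_j)\Big).$$

*Proof.* For (a), use the equivalent norm $\sup_n\|T^nv\|$, in which $\|T\|\le1$. For (b), insert the expansion of $T^n$ into $v_k=T^kv_0+\sum_{j<k}T^{k-1-j}(v_{j+1}-Tv_j)$. ∎

## 3. The input from [GMT17]

All statements here concern infinite volume and zero mass. Numbering refers to the arXiv version. Our $k$ is minus the scale index of that paper. Our field at scale $k$ is normalized so that $\mathsf d^k\psi$ is its $\sqrt{Z_{-k}}\,\psi^{(\le-k)}$.

**Grassmann representation** (Section 2 there). For $x\in\mathbb Z^2$, put $\psi_x=\sqrt2\,(\psi^\mp_+(x)+(-1)^{x_2}\psi^\mp_-(x))$, with the upper sign when $x_1+x_2$ is even. Put $E_{(x,x+e_j)}=i^{j-1}\psi_x\psi_{x+e_j}$. For a string $\gamma$ of adjacent parallel bonds, put
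$$E_\gamma=(-1)^{|\gamma|}(e^\lambda-1)^{|\gamma|-1}\prod_{b\in\gamma}E_b.$$
For a bond source $A=(A_b)$, set
$$U_0(\psi,A)=\sum_{|\gamma|\ge2}E_\gamma+B(A),\qquad B(A)=\sum_{|\gamma|\ge1}\big(e^{\sum_{b\in\gamma}A_b}-1\big)E_\gamma.\tag{3}$$

**Covariances** (Section 6.1 and Appendix C). Let $\chi$ be the radial Gevrey-2 cutoff used there. It equals $1$ near $0$ and is supported in $|p|<2$. For $k\ge1$,
$$\hat\Gamma_{k,z}(p)=\frac{\chi(p)-\chi(2p)}{1+z\chi(p)}\cdot\frac{2^{-k}}{2\,(-i\sin2^{-k}p_1+\omega\sin2^{-k}p_2)}.$$
For $k=0$, $\chi(p)$ is replaced by a similar cutoff supported in $|p|<3$. We write $k=*$ for the limit $k\to\infty$, with the convention $*+1=*$.

By Gevrey regularity, we can fix $\kappa_0$ so that $|\Gamma_{k,z}(x)|\le Ce^{-3\kappa_0\sqrt{|x|}}$. The difference $\Gamma_{k,z}-\Gamma_{*,z}$ obeys this bound with an extra factor $2^{-k}$.

Let $\mathsf D_\omega=2(\partial_1+i\omega\partial_2)$, with fundamental solution $g_\omega(x)=1/(4\pi(x_1+i\omega x_2))$. Let $\mathcal K=-\sum_\omega\int\psi^+_\omega\mathsf D_\omega\psi^-_\omega$. Let $\mathcal K_0$ be its version on $\mathbb Z^2$ with symmetric differences, and put $\mathcal K_k=\mathcal S^k\mathcal K_0$.

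We use the following four facts.

**(I1) Recursion** (Proposition 7; Sections 6.1.3 and 7.1). Up to terms independent of $\psi$ and $A$, the effective potentials satisfy
$$U_{k+1}+z_{k+1}\mathcal K_{k+1}=\mathcal S_{z_k}\mathcal R_{\Gamma_{k,z_k}}U_k,\qquad z_0=0,\tag{4}$$
where $\mathcal S_z$ acts on $\psi$ only. Coefficient by coefficient in $A$,
$$\log\langle e^{\sum_bA_b\mathbf 1_b}\rangle=\lim_kU_k(0,A).$$
The kernels of $U_k(0,A)$ are invariant under lattice translations and the diagonal reflection (Section 6 and Appendix B). Hence so is the measure.

**(I2) Local terms** (Claim 1 and the remark after it). Localize $U_k$ by moving all fields to one lattice point, keeping first derivatives in the $\psi\psi$ term. No quadratic term remains; this is what determines $z_k$. The quartic term is $(1+z_k)^2\lambda_k\,\psi^+_+\psi^-_+\psi^+_-\psi^-_-$. In lattice units, the $A\psi\psi$ term at $x$ is
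$$2t_k\sum_\omega(-1)^{x_1+x_2}(A_{x,1}+i\omega A_{x,2})\psi^+_\omega\psi^-_\omega+2t_k'\sum_\omega\big((-1)^{x_1}A_{x,1}+i\omega(-1)^{x_2}A_{x,2}\big)\psi^+_\omega\psi^-_{-\omega}.$$
Here $A_{x,j}=A_{(x,x+e_j)}$, and $t_k$ is the real ratio $Z^{(1)}_{-k}/Z_{-k}$ of that paper.

**(I3) Flow** (Proposition 10). Uniformly in small $\lambda$,
$$|\lambda_k|\le C|\lambda|,\qquad|\lambda_k-\lambda_*|\le C2^{-\theta_0k},\qquad C^{-1}\le t_k\le C.$$

**(I4) Smooth observables** (Theorems 1 and 3). The estimate (1) holds. For real $\varphi\in C_c^\infty$ with $\int\varphi=0$, and with $h$ pinned at one face, $\epsilon^2\sum_xh_x\varphi(\epsilon x)$ converges in law to a centred Gaussian of variance
$$\mathcal V(\varphi)=-\frac K{2\pi^2}\iint\varphi(x)\varphi(y)\log|x-y|\,dx\,dy.$$

We need the last statement for $h(\varphi_\epsilon)$, where $\varphi_\epsilon=\epsilon^2\varphi(\epsilon\,\cdot)$ and $\varphi$ is a Schwartz function of mean zero. For compactly supported $\varphi$, (1) shows that replacing the Riemann sum by the integral costs $O(\epsilon\sqrt{\log(1/\epsilon)})$ in $L^2$. In general, (1) gives
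$$\langle h(\varphi_\epsilon)^2\rangle=-\tfrac12\iint\varphi(x)\varphi(y)\big\langle(h_{x/\epsilon}-h_{y/\epsilon})^2\big\rangle\le C\iint|\varphi(x)\varphi(y)|\big(1+\big|\log|x-y|\big|\big).\tag{5}$$
So the extension follows by approximation.

## 4. The bulk flow in a smooth external field

For a vector field $a$, define
$$A[a]_{x,1}=-(-1)^{x_1+x_2}\int_{[x,x+e_1]}a_2,\qquad A[a]_{x,2}=(-1)^{x_1+x_2}\int_{[x,x+e_2]}a_1.$$
This is $\sigma_b$ times the flux of $a$ through $b$. For rapidly decreasing $a$, summation by parts gives the exact identity
$$\sum_bA[a]_b\,(\mathbf 1_b-\tfrac14)=h(\operatorname{div}a).\tag{6}$$
If $a$ is a test function, the sum of $A[a]_b$ over the bonds of either direction vanishes, by Poisson summation.

Put $W_k(\psi,a)=U_k(\psi,A[\mathsf d^ka])$. By the last remark and translation invariance, $W_k$ has no $(0,1)$ term. It satisfies (4), with $\mathcal S_z$ now acting on both fields.

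After the substitution $A=A[a]$, the $t'_k$ term in (I2) oscillates, so $\mathcal L$ annihilates it. The remainders of the localization in (I2) carry extra differences, so $\mathcal L$ annihilates them too. Therefore
$$\mathcal LW_k=(1+z_k)^2\lambda_k\mathcal Q+t_k\mathcal J+b_k,\tag{7}$$
where $b_k$ is a local quadratic form in $a$, and
$$\mathcal Q=\int\psi^+_+\psi^-_+\psi^+_-\psi^-_-,\qquad\mathcal J=\sum_\omega\int\psi^+_\omega\mathsf A_\omega\psi^-_\omega,\qquad\mathsf A_\omega=2i\omega(a_1+i\omega a_2).$$

Let $\hat\eta=\chi$ and $\eta_j=4^{-j}\eta(2^{-j}\cdot)$. Put $H_j=g-\eta_j*g$ and $H=H_0$, and regard these also as convolution operators. Then $H_1-H=\Gamma_{*,0}$. Summing dyadic pieces gives
$$|H(x)|\le\frac{Ce^{-2\kappa_0\sqrt{|x|}}}{|x|},\qquad|(H_n-H)(x)|\le\frac{Ce^{-2\kappa_0\sqrt{2^{-n}|x|}}}{1+|x|}.\tag{8}$$

**Proposition 7.** Let $\rho$ be large, then $r$ small, then $\lambda$ small. The $\psi$-dependent part of $W_k$ has norm at most $1/4$, and $\rho^2|z_k|\le1/4$. Moreover:

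(a) $(W_k,z_k)=(W_*,z_*)+O(2^{-\theta k})$ in $\mathfrak B\times\mathbb C$. These objects are continuous at $\lambda=0$, uniformly in $k$.

(b) $W_*$ is invariant under all translations and under the *flip* $\psi^\pm_\omega\mapsto\omega\psi^\pm_\omega$.

(c) At $\lambda=0$ we have $z_*=0$, and the $\psi$-dependent part of $W_*$ is
$$\Theta(a)=\sum_\omega\int\psi^+_\omega\,\mathsf A_\omega(1-H\mathsf A_\omega)^{-1}\psi^-_\omega.$$

*Proof, apart from the convergence of $b_k$.* Terms independent of $\psi$ do not feed back into the recursion, so we omit $b_k$ for now.

*A contraction.* Write the right side of (4) as $\mathcal SW+N_k(W,z)$. The linear term $E^T(W)-W$ has norm at most $(C/\rho)\|W\|$ at radius $3\rho/4$. Together with Lemma 4, this shows that on the ball $\|W\|+\rho^2|z|\le1$:

- $N_k(0,z)=0$;
- $N_k$ has Lipschitz constant $C/\rho$;
- $N_k-N_*$ and its derivative are $O(2^{-k})$.

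Let $I_k=(1-\mathcal L)W_k$. Then $z_{k+1}$ is the coefficient of $\mathcal K$ in $\mathcal LN_k$, and
$$I_{k+1}=\mathcal SI_k+(1-\mathcal L)N_k-z_{k+1}(\mathcal K_{k+1}-\mathcal K).$$
By Lemma 5, $\|\mathcal K_k-\mathcal K\|\le C\rho^22^{-k}$. The same lemma shows that $\|I\|'=\sup_n2^n\|\mathcal S^nI\|$ is an equivalent norm on $\ker\mathcal L$, in which $\|\mathcal S\|\le1/2$.

Regard $\lambda_k$ and $t_k$ as given. For large $\rho$, the map $(I_k,z_k)\mapsto(I_{k+1},z_{k+1})$ is then a $3/4$-contraction in the norm $\|I\|'+\rho^2|z|$. By (3), (7) and (I3), the initial datum and the local terms are $O(\rho^4|\lambda|+\rho^2r)$. This proves the size bounds.

*Convergence at $a=0$.* The terms without $a$ form a closed system driven by $\lambda_k$. By (I3) and the contraction, they converge at a rate $2^{-\theta_1k}$, as does $z_k$. The exponent $\theta_1\le1/4$ does not depend on $\rho$.

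*Convergence of $t_k$.* Let $w_k$ be the $\psi$-dependent part of $W_k$ that is linear in $a$. It lies in $\mathbb C\mathcal J\oplus\ker\mathcal L$ and obeys a linear recursion $w_{k+1}=M_kw_k$. Here $M_k$ is $\mathcal S+\partial_WN_k$, evaluated at $a=0$ and followed by a fixed projection onto that subspace.

We have $M_k=M_*+O(2^{-\theta_1k})$ and $\|M_*-\mathcal S\|\le C/\rho$. So $M_*$ has a dominant eigenvalue $\nu=1+O(1/\rho)$. Lemma 6 gives
$$t_k=\nu^k\big(t_*+O(2^{-\theta_1k/2})\big).$$
For large $\rho$ we have $|\nu|2^{-\theta_1/2}<1$. The bounds $C^{-1}\le t_k\le C$ then force first $t_*\ne0$ and next $\nu=1$.

The contraction now gives exponential convergence of all of $W_k-b_k$, uniformly in $\lambda$. Each $W_k$ is continuous at $\lambda=0$, so the continuity is uniform in $k$.

*Symmetries.* The functional $W_k$ is $2^{1-k}\mathbb Z^2$-periodic. By (3) and (4), it is also invariant under the flip composed with translation by $2^{-k}(1,1)$. Letting $k\to\infty$ on test functions gives (b).

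*The free case.* At $\lambda=0$ we have $z_k=\lambda_k=0$ and $t_k=1$. By (8), $\|\Theta\|\le C\rho^2r$. Summing chains of propagators shows that $\mathcal R$ replaces $H$ by $H_1$ in $\Theta$, and $\mathcal S$ changes it back. So $\Theta$ is a fixed point with local part $\mathcal J$. Uniqueness of the fixed point of a contraction gives (c).

The convergence of $b_k$ is proved after (11), by an argument that does not use it.

### Expectations of defects

Call $a$ *admissible* if it has compact spectrum in $\{|p|<3\}$ and $\|a\|_\infty\le r/2$. Then $W_k(a)=W_k(\cdot,a)$ lies in the unit ball of $\mathfrak V$.

Suppose $a,a'$ are admissible and $a-a'$ is a test function. Then $W_k(a)-W_k(a')$, including its constant term, is defined in $\mathfrak D_0$ by telescoping, since each term contains a factor $a-a'$. Using the covariance $\Gamma_{k,z_k}$, put
$$\Phi_k(a)=W_k(a)-W_k(0),\qquad P_k[a]X=\mathcal S_{z_k}E_{W_k(a)}[X],\qquad P_k=P_k[0].$$

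We have $P_k1=1$. On $\mathfrak D_\kappa$ modulo constants, Lemma 4 gives $\|P_k\|\le\frac89(1+C/\rho)<1$. The factor $\frac89=(\frac43)^2\cdot\frac12$ comes from the terms of degree two. Hence
$$\ell_k(X)=\lim_{n\to\infty}(P_n\cdots P_kX)(0)$$
defines uniformly bounded linear forms on $\mathfrak D_0$. They satisfy $\ell_k=\ell_{k+1}P_k$ and $\ell_k=\ell_*+O(2^{-\theta k})$, and they are continuous at $\lambda=0$. The same estimate shows that $P_*$ has dominant eigenvalue $1$.

For every complex $A\in\ell^1$,
$$\langle e^{\sum_bA_b\mathbf 1_b}\rangle=\ell_0(e^{B(A)}).\tag{9}$$
To see this, note that $|e^{\sum_\gamma A_b}-1|\le e^{\|A\|_1}\sum_\gamma|A_b|$. So both sides are entire on $\ell^1$, with no further restriction on $\lambda$. By (2) and (4), $(P_{k-1}\cdots P_0e^{B(A)})(0)=e^{U_k(0,A)}$ as Taylor series. Now (I1) identifies the Taylor coefficients of the two sides of (9).

For admissible test functions $a$, (2) and (4) also give
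$$\ell_k\big(Xe^{\Phi_k(\mathsf da)}\big)=\ell_{k+1}\big(P_k[\mathsf da]X\cdot e^{\Phi_{k+1}(a)}\big).\tag{10}$$
Taking $X=1$ and using (6) and (9), we obtain
$$\langle e^{h(\operatorname{div}\mathsf d^ka)}\rangle=\ell_k(e^{\Phi_k(a)}).\tag{11}$$

*End of the proof of Proposition 7.* The increments $b_{k+1}-b_k$ are components of $\mathcal LN_k$, so they converge exponentially. For real $a$, replace $a$ by $ta$ in (11) and differentiate twice at $t=0$. This gives
$$\langle h(\operatorname{div}\mathsf d^ka)^2\rangle=2b_k(a)+O(1).$$
The left side is bounded, by (5). Hence the increments tend to zero, and $b_k$ converges exponentially. ∎

Letting $k\to\infty$ shows that (10) also holds for $k=*$. By (11) and (I4),
$$\ell_*(e^{\Phi_*(a)})=e^{\frac12\mathcal V(\operatorname{div}a)}.\tag{12}$$
This holds first for purely imaginary $a$, and then for all admissible test functions by analytic continuation.

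## 5. Point charges

### The transfer operator

Let $u(x)=x/(2\pi|x|^2)$ and $u_j=\eta_j*u$. Then $\operatorname{div}u=\delta_0$, $\mathsf du=u$ and $\mathsf du_j=u_{j+1}$. Summing dyadic pieces gives
$$|u_j(x)|\le\frac C{2^j+|x|},\qquad|(u-u_j)(x)|\le\frac C{|x|}e^{-c\sqrt{2^{-j}|x|}}.\tag{13}$$

All charges will lie in a fixed bounded open rectangle $\Omega\subset\{|\operatorname{Re}\alpha|<3\pi/2\}$ containing $\mathcal A$ and $\pm\pi$. Choose $M$ so that $\|\alpha u_j\|_\infty\le r/16$ for $j\ge M$ and $\alpha\in\Omega$. Then choose $0<\kappa\le\kappa_0/2$ so that the exponential in (13) is at most $e^{-3\kappa\sqrt{|x|}}$ for $j\le M+1$.

Define
$$T_k[a,a']X=P_k[a']\big(Xe^{W_k(a)-W_k(a')}\big),\qquad T(\alpha)=T_*[i\alpha u_M,\,i\alpha u_{M+1}].$$
The exponent here need not be small in the defect norm.

**Lemma 8.** Assume that all backgrounds below are admissible.

(a) Let $f=a-a'$ be a test function with $|f(x)|\le Ce^{-3\kappa\sqrt{|x|}}$. Then $T_k[a,a']$ is bounded on $\mathfrak D_\kappa$, and it is Lipschitz in $W_k$, $z_k$ and the covariance. The same holds on $\mathfrak D_0$ if $f$ is a sum of $N$ translates of such functions, uniformly in the translations. The operator $T(\alpha)$ is holomorphic on $\Omega$.

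(b) Keep $f$ fixed, and change $a'$ by a field of size at most $\epsilon$ on $|x|\le d$. Then $T_k[a'+f,a']$ changes by $O(\epsilon+e^{-c\sqrt d})$ as an operator on $\mathfrak D_\kappa$.

(c) Let $f_j$ and $X_j$, $j\le N$, be fields as in (a) and defects of norm at most $1$, translated to points $\xi_j$ at mutual distance at least $d$. Then, in $\mathfrak D_0$,
$$T_k\Big[a'+\sum_jf_j,\,a'\Big]\prod_jX_j=\prod_jT_k[a'+f_j,a']X_j+O(e^{-c\sqrt d}).$$

*Proof.* (a) Each term of $W_k(a)-W_k(a')$ contains a factor $f(x)$. Sum over the unit square containing $x$, and use $\max_i|x_i|\le|x|+\operatorname{diam}\mathbf x$. The number of choices of this factor is harmless, because $\|a\|_\infty,\|a'\|_\infty\le r/2$. So the exponent is a defect, and Lemma 4 applies.

(b) Let $f'$ be the change of background. The change in the exponent is a mixed second difference, and each of its terms contains $f(x)f'(x')$. Terms with $|x'|\le d$ are $O(\epsilon)$. In the others $|x|+\operatorname{diam}\mathbf x\ge d$, so the spare decay gives a factor $e^{-\kappa\sqrt d}$.

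The change in $P_k[a']Y$ is
$$\mathcal S_{z_k}\int_0^1E_{V_t}\big[Y;\,W_k(a'+f')-W_k(a')\big]\,dt,$$
where $V_t$ interpolates between the two potentials. Each term contains a factor $f'(x')$. The proof of Lemma 4 controls the weight $e^{\kappa\sqrt{\max|x|}}$ over all points of the cluster, including $x'$. After dilation, only the weight with $\kappa/\sqrt2$ is needed. So terms with $|x'|>d$ gain a factor $e^{-\kappa\sqrt d/4}$.

(c) The exponent on the left differs from the sum of the exponents on the right by mixed differences containing $f_i(x)f_j(x')$ with $i\ne j$. These are $O(e^{-\kappa\sqrt d})$. Now apply the moment–cumulant formula for $E_{W_k(a')}$ and the last assertion of Lemma 4. ∎

### Several charges

Fix $N\ge1$, faces $x_j$ as in Theorem 1, and charges $\alpha_j\in\Omega$, not necessarily of sum zero. Let $d_0$ and $M'$ be large integers depending on $N$ and $L$. Choose $n$ with $d_0\le2^{-n}R<2d_0$, and put $y_j=2^{-n}x_j$. When $N=1$, $n$ is a free parameter. Define
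$$v_j=-u_{M'}(\cdot-y_j)-(y_j-y_1)\int_0^1\eta_{M'}\big(\cdot-y_1-t(y_j-y_1)\big)\,dt,$$
so that $\operatorname{div}v_j=-\eta_{M'}(\cdot-y_1)$. For $q\ge0$, put
$$a^q=\sum_ji\alpha_j\big(u_M(\cdot-2^qy_j)+\mathsf d^qv_j\big).$$
Each $a^q$ is a test function, and
$$a^{q+1}-\mathsf da^q=\sum_ji\alpha_j\,(u_M-u_{M+1})(\cdot-2^{q+1}y_j).\tag{14}$$
By (13), for large $d_0$ and $M'$ the fields $a^q$ are admissible. So are the fields obtained by adding any of the terms in (14) to $\mathsf da^q$. This places no new condition on $M$ or $\lambda$.

The quantity we study is
$$Z=\Big\langle\exp\sum_ji\alpha_j\,h\big(\delta_{x_j}-\eta_{M'+n}(\cdot-x_1)\big)\Big\rangle.$$
For neutral charges it is the correlator in Theorem 1. For $k+q=n$, or for $k=*$, define multilinear forms on $\mathfrak D_\kappa$ by
$$\Lambda_{k,q}(X_1,\dots,X_N)=\ell_k\Big(e^{\Phi_k(a^q)}\prod_j\tau_{2^qy_j}X_j\Big).$$

Let $T_{k,j}$ be $T_k[i\alpha_ju_M,i\alpha_ju_{M+1}]$, with $W_k$ translated by $-2^{-k}x_j$. It depends only on $k$, $\alpha_j$ and $x_j$ modulo $2\mathbb Z^2$. Put $T_{*,j}=T(\alpha_j)$. By Proposition 7,
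$$T_{k,j}=T(\alpha_j)+O(2^{-\theta k}).\tag{15}$$

**Proposition 9.** Suppose $\|T(\alpha_j)^k\|\le Cm_j^k$ for all $k$, where $c\le m_j\le C$. Put $m=\prod_jm_j$. Then
$$\|\Lambda_{*,q}\|\le Cm^q,\qquad\Lambda_{*,q+1}=\Lambda_{*,q}\circ\bigotimes_jT(\alpha_j)+O(m^q2^{-q}).\tag{16}$$
Moreover, there are defects $X_j^0$, holomorphic in $\alpha_j$ and otherwise depending only on $x_j$ modulo $2\mathbb Z^2$, with the following property. Put $X_j^k=T_{k-1,j}\cdots T_{0,j}X_j^0$. For a small fixed $c_1>0$ and $q=\lfloor c_1n\rfloor$,
$$Z=\Lambda_{*,q}(X_1^{n-q},\dots,X_N^{n-q})+O(m^n2^{-\theta n}).\tag{17}$$

*Proof.* *A crude bound.* Let $\bar\Lambda_{k,q}(X)=\ell_k(e^{\Phi_k(a^q)}X)$ for $X\in\mathfrak D_0$. By (10),
$$\bar\Lambda_{k,q+1}=\bar\Lambda_{k+1,q}\circ T_k[a^{q+1},\mathsf da^q].$$
Iterate down to $q=0$. By (14), Lemma 8(a) and Proposition 7,
$$\|\bar\Lambda_{k,q}\|\le C^{q+1},\qquad\|\bar\Lambda_{k,q}-\bar\Lambda_{*,q}\|\le C^{q+1}2^{-\theta k}.\tag{18}$$

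*One step.* Apply Lemma 8(c). By (18), its error contributes $C^{q+1}e^{-c2^{q/2}}=O(m^q2^{-q})$.

On the disc of radius $2^q$ about $2^{q+1}y_j$, the field $\mathsf da^q$ differs from $i\alpha_ju_{M+1}(\cdot-2^{q+1}y_j)$ by $O(2^{-q})$. Lemma 8(b) therefore gives
$$\Lambda_{k,q+1}=\Lambda_{k+1,q}\circ\bigotimes_j\big(T_{k,j}+O(2^{-q})\big)+O(m^q2^{-q}).$$
By (15), the deviations of these operators from $T(\alpha_j)$ are summable along the iteration. Lemma 6(a) then gives $\|\Lambda_{k,q}\|\le Cm^q$. Substituting this bound back,
$$\Lambda_{k,q+1}=\Lambda_{k+1,q}\circ\bigotimes_jT_{k,j}+O(m^q2^{-q}).\tag{19}$$
The case $k=*$ is (16).

*The initial defect.* Let $A^j=A[i\alpha_j(u-u_M)(\cdot-x_j)]$. It is summable, because the singularity lies at the centre of a face. By (6) and (9),
$$Z=\bar\Lambda_{0,n}\Big(\exp\Big\{B\big(A[a^n]+\textstyle\sum_jA^j\big)-B(A[a^n])-\frac14\sum_{j,b}A^j_b\Big\}\Big).$$
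Define $X_j^0$ by
$$\tau_{x_j}X_j^0=\exp\Big\{B\big(A[i\alpha_ju(\cdot-x_j)]\big)-B\big(A[i\alpha_ju_M(\cdot-x_j)]\big)-\textstyle\frac14\sum_bA_b^j\Big\}.$$

In (3), a first difference of $B$ contains a factor $e^{\sum_\gamma A^j_b}-1$, and a mixed difference contains two factors of this kind. The remaining exponentials are at most $Ce^{r|\gamma|}$. So the estimates on exponents in the proof of Lemma 8 apply.

They show that the argument of $\bar\Lambda_{0,n}$ equals $\prod_j\tau_{x_j}(X_j^0+O(2^{-n}))$, up to $O(e^{-c2^{n/2}})$ in $\mathfrak D_0$. Hence
$$Z=\Lambda_{0,n}(X_1^0,\dots,X_N^0)+O(m^n2^{-n}).$$

*Conclusion.* We have $\|X_j^k\|\le Cm_j^k$. Iterating (19) gives
$$Z=\Lambda_{n-q,q}(X_1^{n-q},\dots,X_N^{n-q})+O(m^n2^{-q}).$$
By (18), replacing $\Lambda_{n-q,q}$ by $\Lambda_{*,q}$ costs $m^nC^{q+1}2^{-\theta(n-q)}$. Taking $c_1$ small proves (17). ∎

### The eigenvalue near zero

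Put $\mu(\alpha)=2^{-\Delta(\alpha)/2}$. By (12) and the scale invariance of $\mathcal V$,
$$\Lambda_{*,q}(1,\dots,1)=\exp\Big\{-\tfrac12\mathcal V\Big(\sum_j\alpha_j\big(\eta_{M-q}(\cdot-y_j)-\eta_{M'}(\cdot-y_1)\big)\Big)\Big\}.$$
The self-energies are $\iint\eta_{M-q}(x)\eta_{M-q}(y)\log|x-y|=-q\log2+\text{const}$. All other terms converge as $q\to\infty$. So
$$\mathcal F=\lim_{q\to\infty}\Lambda_{*,q}(1,\dots,1)\prod_j\mu(\alpha_j)^{-q}\quad\text{exists and is nonzero.}\tag{20}$$
For neutral charges,
$$\mathcal F=\prod_je^{c_MK\alpha_j^2}\prod_{i<j}|y_i-y_j|^{K\alpha_i\alpha_j/2\pi^2},\tag{21}$$
where $c_M$ depends only on $M$. For $N=1$, $\mathcal F$ is the exponential of a constant times $K\alpha_1^2$.

**Lemma 10.** For $\alpha$ near $0$, $T(\alpha)$ has dominant eigenvalue $\mu(\alpha)$.

*Proof.* Since $T(0)=P_*$, there is a holomorphic dominant eigenvalue $\nu(\alpha)$ near $0$, with $\nu(0)=1$. Take $N=1$ and $m=|\nu|$. Then (16) and (20) give $|\mu/\nu|\le1$, with equality at $\alpha=0$. The maximum principle gives $\nu=\mu$. ∎

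## 6. The spectral gap

In this section $\lambda=0$. For $a=i\alpha u$ and $s=\alpha/2\pi$, the potential in $\Theta$ is
$$\mathsf A_\omega=-\omega s\,\mathsf D_\omega\log|x|.$$

### The one-particle problem

Fix $\omega$ and drop it from the notation. Let $\mathsf A=\sigma\mathsf D\log|x|$ with $|\operatorname{Re}\sigma|<1$.

By (8), the kernel $e^{\kappa_0\sqrt{|x-y|}}|H(x-y)|\,|y|^{-1}$ acts boundedly on functions that are $O(1+|x|^{-1/2})$. So for small $\sigma$, the operator $\mathcal G=(1-H\mathsf A)^{-1}$ is given by its Neumann series. For the same reason, $\Theta(i\alpha u)$ is a small element of $\mathfrak V$ when $\alpha$ is small.

Put
$$S_n=\mathsf d^n+(H_n-H)\mathsf A\,\mathsf d^n\mathcal G.$$
Scaling gives $(1-H_n\mathsf A)\mathsf d^n=\mathsf d^n(1-H\mathsf A)$. Hence, for small $\sigma$,
$$S_n=(1-H\mathsf A)\,\mathsf d^n\mathcal G=S_1^n.$$

Let $w(x)=e^{\kappa'\sqrt{|x|}}$ with $0\le\kappa'\le\kappa_0$, and put $|f|_w=\sup|f|/w$. In the next lemma, operators act on continuous $f$ after convolution with $\tilde\eta$. This convolution does not change test functions.

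**Lemma 11.** There is a discrete subset $\mathcal E$ of $\{|\operatorname{Re}\sigma|<1\}$, independent of $\kappa'$, such that $\mathcal G$ continues holomorphically to the complement of $\mathcal E$. The following hold locally uniformly on that complement.

(a) If $\max(0,-\operatorname{Re}\sigma)<\beta<1$, then
$$|\mathcal Gf(x)|\le C(1+|x|^{-\beta})\,w(x)|f|_w,\qquad|S_nf|_w\le C2^{n(\beta-1/2)}|f|_w.$$

(b) If $|\sigma+\frac12|\le\frac1{100}$, then, in the norm $|\cdot|_w$,
$$S_nf=2^{-n(\sigma+1/2)}\,l(f)\,e_\sigma+O(2^{-n/4}|f|_w).$$
Here $e_\sigma=\eta*|x|^\sigma$ is bounded and nonzero, and $l$ is a bounded linear form that does not vanish identically on test functions.

*Proof.* *Removing the singularity.* Let $\vartheta$ be $\sigma\log|x|$ times a smooth cutoff that equals $1$ near $0$ and is supported in the unit disc. Put $\mathsf A_0=\mathsf D\vartheta$ and $\mathsf A_1=\mathsf A-\mathsf A_0$. Then $\mathsf A_1$ is smooth, vanishes near $0$, and tends to $0$ at infinity.

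Let $\mathcal Y$ be the space of $F$ such that $F$ and the distribution $\mathsf DF$ are continuous, with norm $|F|_w+|\mathsf DF|_w$. For $F\in\mathcal Y$, set
$$\mathsf JF=e^{\vartheta}v,\qquad v=F+g*\big((e^{-\vartheta}-1)\mathsf DF\big).$$
Then $\mathsf Dv=e^{-\vartheta}\mathsf DF$ is locally in $L^p$ for some $p>2$, so $v$ is locally Hölder continuous. If $\operatorname{Re}\sigma\le0$, then $\mathsf Dv$ is locally bounded, and the Hölder exponent can be taken to be $3/4$.

We have $(\mathsf D-\mathsf A_0)\mathsf JF=\mathsf DF$. No point mass appears at $0$, because $\operatorname{Re}\sigma>-1$. Thus $\mathsf JF-g*(\mathsf A_0\mathsf JF)-F$ is annihilated by $\mathsf D$ and tends to zero at infinity. By Liouville's theorem it vanishes. Consequently
$$(1-H\mathsf A)\mathsf JF=F-\mathsf CF,\qquad\mathsf CF=H*(\mathsf A_1\mathsf JF)-\eta*g*(\mathsf A_0\mathsf JF).$$

*Compactness.* The map $F\mapsto\mathsf A_1\mathsf JF$ is compact into the continuous functions with norm $|\cdot|_w$, by the Arzelà–Ascoli theorem and the decay of $\mathsf A_1$. Convolution with $H$ maps that space boundedly into $\mathcal Y$, since $\mathsf DH=\delta_0-\eta$.

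In the second term, $\mathsf A_0\mathsf JF$ is bounded in $L^1$ and supported in the unit disc. The kernel $\eta*g$ is smooth and tends to zero at infinity, as do its derivatives. So this term is compact too.

Thus $\mathsf C$ is compact on $\mathcal Y$, is holomorphic in $\sigma$, and vanishes at $\sigma=0$. By the analytic Fredholm theorem, $1-\mathsf C$ is invertible off a discrete set $\mathcal E$ when $\kappa'=\kappa_0$. It is then injective on the smaller spaces with $\kappa'<\kappa_0$, and so is invertible on them as well.

The required continuation is $\mathcal G=\mathsf J(1-\mathsf C)^{-1}$. It agrees with the Neumann series for small $\sigma$, by uniqueness. It satisfies the first bound in (a).

*The bound on $S_n$.* By (8), $|(H_n-H)\mathsf A\mathsf d^n\mathcal Gf(x)|$ is at most
$$C2^{-n/2}w(x)|f|_w\int\frac{e^{-\kappa_0\sqrt{2^{-n}|x-y|}}}{1+|x-y|}\cdot\frac{1+2^{n\beta}|y|^{-\beta}}{|y|}\,dy.$$
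Both factors in the integrand are radially decreasing, so the integral is largest at $x=0$. There it is $O(n+2^{n\beta})$. This proves (a).

*Part (b).* Write $\mathcal Gf=e^\vartheta v$ and put $l(f)=v(0)$. The Hölder bound gives
$$|\mathcal Gf(x)-l(f)|x|^\sigma|\le Cw(x)|f|_w.$$
By the previous estimate with $\beta=1/4$, this remainder contributes $O(2^{-n/4})$ to $S_n$.

For the main term, $\mathsf d^n|x|^\sigma=2^{-n(\sigma+1/2)}|x|^\sigma$ and $\mathsf A|x|^\sigma=\mathsf D|x|^\sigma$. Moreover,
$$(H_n-H)*\mathsf D|x|^\sigma=(\eta-\eta_n)*|x|^\sigma=e_\sigma+O(2^{n\operatorname{Re}\sigma}).$$
This gives the expansion.

Finally, $l$ is holomorphic off $\mathcal E$, and $l(f)=f(0)$ at $\sigma=0$. Fix a test function with $f(0)\ne0$, and add the zeros of $l(f)$ to $\mathcal E$. ∎

By the Riesz representation theorem, these operator bounds are weighted total-variation bounds on kernels. We will use the following consequence. Suppose an operator has norm at most $b$ for both $w=1$ and $w=e^{\kappa\sqrt{|x|}}$. Substituting it into every field of a defect of degree $d\ge1$ multiplies the norm by at most $d\,b^d$. This follows from $\max_iw(x_i)\le\sum_iw(x_i)$.

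### The many-particle problem

Call $\alpha$ *exceptional* if $\pm\alpha/2\pi\in\mathcal E$ for some $\omega$. Enlarge $\mathcal A$ slightly, so that its boundary contains no exceptional point. Choose $\delta_0\le1/100$ so that the circles $|\alpha\mp\pi|=\delta_0$ lie in $\Omega$ and contain no exceptional point. These three contours do not depend on $\rho,r,M,\kappa$.

By Proposition 7(b), for every small $\lambda$ the operator $T(\alpha)$ splits as $T_+(\alpha)\oplus T_-(\alpha)$, acting on flip-even and flip-odd defects.

**Proposition 12.** Let $\lambda=0$, and let $\rho$ be large enough.

(a) For $\alpha\in\mathcal A$, $T(\alpha)$ has dominant eigenvalue $\mu(\alpha)$.

(b) For $|\alpha-\pi|\le\delta_0$, the operators $T_+(\pm\alpha)$ have dominant eigenvalue $\mu(\alpha)$, and the operators $T_-(\pm\alpha)$ have dominant eigenvalue $\mu(2\pi-\alpha)$.

*Proof.* *Step 1: a Gaussian defect.* For non-exceptional $\alpha\in\Omega$, put
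$$X_*=\exp\{\Theta(i\alpha u)-\Theta(i\alpha u_M)\}.$$
If $\mathsf A'$ is the potential of $i\alpha u_M$, the exponent means the quadratic form with kernel
$$(1-\mathsf A'H)^{-1}(\mathsf A-\mathsf A')\,\mathcal G.$$
By (13) and Lemma 11(a), this form lies in $\mathfrak D_\kappa$ and is holomorphic in $\alpha$. So multiplication by $X_*$ is a bounded invertible operator on $\mathfrak D_\kappa$.

*Step 2: conjugation.* Let $\alpha$ be small, and let $Y$ be a defect of finite degree. Apply (2) with $V=\Theta(i\alpha u_{M+1})$ and $V+U=\Theta(i\alpha u)$. Since $\mathsf du=u$ and $\mathsf du_M=u_{M+1}$, we get
$$T(\alpha)(X_*Y)=\nu\,X_*\,\mathcal SE_{\Theta(i\alpha u)}[Y]$$
for a scalar $\nu$ close to $1$. Taking $Y=1$ shows that $\nu$ is an eigenvalue. By Lemma 10, $\nu=\mu(\alpha)$.

The expectation on the right is Gaussian. Write $\Gamma=\Gamma_{*,0}$ and $Q=\mathsf A\mathcal G$. Summing chains replaces $\psi^-$ by $(1-\Gamma Q)^{-1}\psi^-$ and the covariance by $(1-\Gamma Q)^{-1}\Gamma$. Also
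$$(1-\Gamma Q)^{-1}\mathsf d=(1-H\mathsf A)(1-H_1\mathsf A)^{-1}\mathsf d=S_1.$$
The field $\psi^+$ transforms by the transpose. Since $H$ and $\Gamma$ are odd, transposition only changes the sign of $\sigma$.

So $\psi^\pm_\omega$ has exponent $\sigma=\pm\omega s$. Write $S_n^\pm$ for the corresponding operators. Iterating gives
$$T(\alpha)^n(X_*Y)=\mu(\alpha)^n\,X_*\cdot(E_{\Sigma_n}Y)(S_n\psi),\tag{22}$$
where $E_{\Sigma_n}$ is Gaussian convolution with covariance
$$\Sigma_n=\sum_{j<n}S^-_{j+1}\mathsf d^{-1}\,\Gamma\,(S_j^+)^{\mathsf T}.$$
Both sides of (22) are holomorphic on the connected set of non-exceptional points of $\Omega$. So (22) holds on all of that set.

*Step 3: the choice of $\rho$.* Apply Lemma 11(a), with $w=1$, to the Gram vectors of $\Gamma$. For any $\epsilon>0$, the square of the Gram constant of the $j$-th term of $\Sigma_n$ is at most $C2^{j(|\operatorname{Re}s|+\epsilon-1)}$. Squares of Gram constants add when covariances are summed. Hence the $\Sigma_n$ have a common Gram constant $\mathsf g$ on the three contours.

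This constant does not depend on $\rho,r,M,\kappa$. We may therefore assume from the start that $\rho\ge4\mathsf g$.

Then $E_{\Sigma_n}$ has norm at most $1$ from radius $\rho$ to radius $\rho/2$. It converges to $E_{\Sigma_\infty}$ with error $O(2^{n(|\operatorname{Re}s|+\epsilon-1)})$, by Cauchy's estimate along $\Sigma_n+t(\Sigma_\infty-\Sigma_n)$. The bounds below are uniform in the degree of $Y$, so they extend to all of $\mathfrak D_\kappa$.

*Step 4: the contours.* On $\partial\mathcal A$ we have $|\operatorname{Re}s|<1/2$, so we can take $\beta<1/2$ for all four fields. Then $S_n\to0$ exponentially. By (22),
$$\mu^{-n}T^n(X_*Y)\to X_*\cdot(E_{\Sigma_\infty}Y)(0)$$
exponentially in operator norm. The limit is a rank-one projection.

On $|\alpha-\pi|=\delta_0$, Lemma 11(b) applies to $\psi^-_+$ and $\psi^+_-$, with linear forms $l_1,l_2$. For the other two fields, $S_n=O(2^{-n/4})$.

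Expand (22) accordingly. By anticommutativity, each of $l_1(\psi^-_+)$ and $l_2(\psi^+_-)$ occurs at most once in a term. The terms containing a remainder factor sum to $O(2^{n/50-n/4})$. Since all degrees are even, only two other terms remain:
$$\mu^{-n}X_*^{-1}T^n(X_*Y)=(E_{\Sigma_\infty}Y)(0)+2^{n(2s-1)}\,c(Y)\,l_1(\psi^-_+)\,l_2(\psi^+_-)+O(2^{-n/5}\|Y\|_\kappa).$$
Here $c$ is a bounded linear form. It is nonzero, because $c(\psi^-_+(x)\psi^+_-(x))=e_{-s}(x)^2$.

The first term is flip-even and the second is flip-odd. Also $X_*$ is flip-even, and $\mu(\alpha)2^{2s-1}=2^{-(1-s)^2}=\mu(2\pi-\alpha)$. This proves (b) on the circle about $\pi$. The circle about $-\pi$ is treated in the same way, with $\omega$ reversed.

*Step 5: the interiors.* The operators $\mu^{-n}T^n$ are holomorphic on all of $\Omega$, including the exceptional points. They form an exponentially Cauchy sequence on $\partial\mathcal A$. By the maximum principle, they do so on $\mathcal A$. The limit is a continuous family of projections, so it has rank one everywhere. This proves (a). The same argument, applied to each of $T_\pm$ on the two discs, proves (b). ∎

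## 7. Proofs of the main results

### Proof of Theorem 1

By Proposition 7 and Lemma 8(a), $T(\alpha)$ is norm-continuous at $\lambda=0$, uniformly in $\alpha$. So by Proposition 12(a), for small $\lambda$ it has a holomorphic dominant eigenvalue on $\mathcal A$. By Lemma 10 and the identity theorem, this eigenvalue is $\mu(\alpha)$, now with $K=K(\lambda)$. Let $\Pi(\alpha)$ be the associated projection.

Apply Proposition 9 with $m_j=|\mu(\alpha_j)|$. By (15), (16) and Lemma 6,
$$X_j^k=\mu(\alpha_j)^k\big(X_j^\infty+O(2^{-\theta k})\big),\qquad\Lambda_{*,q}=\prod_j\mu(\alpha_j)^q\,\big(\Lambda_\infty+O(2^{-\theta q})\big).$$
Here $X_j^\infty$ lies in the range of $\Pi(\alpha_j)$, and $\Lambda_\infty=\Lambda_\infty\circ\bigotimes_j\Pi(\alpha_j)$.

By (20), $\Lambda_\infty(1,\dots,1)=\mathcal F\ne0$. So $\Pi(\alpha_j)1$ is nonzero and spans the range of $\Pi(\alpha_j)$. Write $X_j^\infty=\tilde C_{x_j}(\alpha_j)\,\Pi(\alpha_j)1$. The scalar $\tilde C_{x_j}$ does not depend on the other charges. Now (17) becomes
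$$Z=\prod_j\mu(\alpha_j)^n\,\Big(\mathcal F\prod_j\tilde C_{x_j}(\alpha_j)+O(2^{-\theta n})\Big).\tag{23}$$

Take $N=1$. Then (23) exhibits $\tilde C_x$ as a uniform limit of holomorphic functions. The limit is also uniform in $\lambda$, and for fixed $n$ the quantity $Z$ is continuous at $\lambda=0$, by (9). So $\tilde C_x$ is continuous at $\lambda=0$, uniformly in $\alpha$.

Reflection in the diagonal through $x$ reverses the sign of height differences, and $\eta$ is radial. Hence $\tilde C_x$ is even. A lattice translation preserves height differences up to a global sign. Hence $\tilde C_x=\tilde C$ does not depend on $x$.

Put $C_\lambda(\alpha)=e^{c_MK\alpha^2}\tilde C(\alpha)$, so that $C_\lambda(0)=1$. For neutral charges, $\sum_j\alpha_j^2=-2\sum_{i<j}\alpha_i\alpha_j$. So (21) and (23) give the asymptotic formula, once we know that $C_\lambda$ has no zeros. By continuity in $\lambda$, it suffices to compute $C_0$.

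Let $\lambda=0$, $x=(\frac12,\frac12)$ and $y=x+(n,n)$. Then $h_y-h_x=\sum_{j=1}^n(o_j-\frac12)$, where $o_j$ indicates that the vertex $(j,j)$ is matched to the south or to the east.

By the determinantal formula for dimer probabilities [Ke] and multilinearity, the $o_j$ form a determinantal process with a Toeplitz kernel. Inserting the Fourier formula for the inverse Kasteleyn matrix, its symbol is
$$\int_0^{2\pi}\frac{e^{-ik}(1-ie^{ip})}{e^{-ik}(1-ie^{ip})-e^{ik}(1-ie^{-ip})}\,\frac{dk}{2\pi}=\mathbf 1_{\{\sin p>0\}}.$$
Thus $\langle e^{i\alpha(h_y-h_x)}\rangle$ is the $n\times n$ Toeplitz determinant whose symbol equals $e^{\pm i\alpha/2}$ on the two half-circles.

For $|\operatorname{Re}s|<1/2$, the Fisher–Hartwig theorem for jump singularities (Basor, Ehrhardt; see [DIK, Theorem 1.1]) says that this determinant is asymptotic to
$$G(1+s)^2G(1-s)^2\,(2n)^{-2s^2}.$$
Since $|x-y|=\sqrt2\,n$, we obtain the stated $C_0$. It has no zeros for $|\operatorname{Re}s|<1$. ∎

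### Proof of Theorem 2

Take $N=2$, with charges $(\alpha,-\alpha)$ at $(x_1,x_2)=(x,y)$. By Proposition 12(b) and perturbation theory, for $|\alpha-\pi|\le\delta_0$ and small $\lambda$, the operators $T_\pm(\alpha)$ and $T_\pm(-\alpha)$ have dominant eigenvalues $\nu_\pm(\alpha)$ and $\nu_\pm(-\alpha)$. The rate of convergence is uniform. Put $p_\pm(\alpha)=\nu_\pm(\alpha)\nu_\pm(-\alpha)$.

*A two-term expansion.* Let $\mathcal U=\{|\alpha-\pi|<2\delta\}$. If $\delta$ and $\lambda$ are small, all four eigenvalues are as close as we wish to $2^{-1/4}$ on $\mathcal U$.

Apply Proposition 9 with $m_j=\max_\pm|\nu_\pm(\alpha_j)|$. Then apply Lemma 6(b) to $m_j^{-k}X_j^k$ and to $m^{-q}\Lambda_{*,q}$. By flip invariance, $\Lambda_{*,q}$ vanishes on a pair of defects of opposite flip parity. So (17) gives
$$Z=F_+(\alpha)\,p_+(\alpha)^n+F_-(\alpha)\,p_-(\alpha)^n+O(m^n2^{-\theta n}).\tag{24}$$
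The exponent $\theta$ here does not deteriorate as $\delta$ decreases.

By the formula in Lemma 6(b), the functions $F_\pm$ are holomorphic and uniformly bounded on $\mathcal U$. By the translation invariance of $W_*$, they depend on the two faces only through $y_2-y_1$ and their classes modulo $2\mathbb Z^2$.

Fix $\delta$ so small that, for small $\lambda$, the error in (24) is $O(|\mu(\alpha)|^{2n}2^{-\theta n/2})$ on $\mathcal U$, and likewise with $\mu(2\pi-\alpha)$ in place of $\mu(\alpha)$.

*The first term.* Let $\mathcal U_+=\{|\alpha-\pi+\delta|\le\delta/2\}$. On this disc, for small $\lambda$, we have $|p_-|\le(1-c)|\mu^2|$, and Theorem 1 applies. Comparing it with (24) gives
$$F_+(\alpha)\,|y_1-y_2|^{\Delta(\alpha)}\big(p_+(\alpha)/\mu(\alpha)^2\big)^n=C_\lambda(\alpha)^2+O(2^{-\theta'n})\quad\text{on }\mathcal U_+.$$
Along the sequence $x_2=x_1+(2^nd_0,0)$, with $x_1$ fixed, the factor $F_+|y_1-y_2|^\Delta$ does not depend on $n\ge1$. Since $C_\lambda\ne0$, this forces $p_+=\mu^2$ on $\mathcal U_+$, and hence on $\mathcal U$.

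For arbitrary faces, the functions $F_+|y_1-y_2|^\Delta$ are therefore uniformly bounded on $\mathcal U$ and converge on $\mathcal U_+$ at a power rate in $R$. By Vitali's theorem, they converge on $\mathcal U$ to a holomorphic extension of $C_\lambda^2$. By the two-constants theorem, the rate is a power of $R$ on $|\alpha-\pi|\le\delta$.

These extensions are bounded uniformly in $\lambda$. By Vitali's theorem again, they converge to $C_0^2$ as $\lambda\to0$. So they have no zeros on $|\alpha-\pi|\le\delta$ when $\lambda$ is small.

*The second term.* On $2\pi-\mathcal U_+$, use the exact identity $Z(\alpha)=\varepsilon_{xy}Z(\alpha-2\pi)$ and repeat the argument. It gives $p_-(\alpha)=\mu(2\pi-\alpha)^2$ and, for $|\alpha-\pi|\le\delta$,
$$F_-(\alpha)\,|y_1-y_2|^{\Delta(2\pi-\alpha)}=\varepsilon_{xy}\,C_\lambda^2(2\pi-\alpha)+O(R^{-\theta}).$$
Substituting both results into (24) proves the theorem. ∎

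### Proof of Corollary 3

Write $Z(\alpha)=\langle e^{i\alpha(h_x-h_y)}\rangle$. For large $R$, Theorem 1 gives
$$\log Z(\alpha)=-\Delta(\alpha)\log R+2\log C_\lambda(\alpha)+O(R^{-\theta})\qquad(|\alpha|\le\varrho).$$
Part (a) follows from Cauchy's estimates and the evenness of $C_\lambda$.

For (b), use this formula with $\varrho=\pi-\delta$. On $[-\varrho,\varrho]$ it gives
$$Z(\alpha)=e^{-V\alpha^2/2}\big(1+O(\alpha^4)+O(R^{-\theta})\big).$$
On the rest of $[-\pi,\pi]$, Theorem 2 gives $Z(\alpha)=O(R^{-1/4})$. Insert these bounds into
$$\mathbb P(h_x-h_y=t)=\frac1{2\pi}\int_{-\pi}^\pi e^{-i\alpha t}Z(\alpha)\,d\alpha.$$
Since $V\asymp\log R$, the claim follows. ∎
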